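# On flat corner domination without spin and the hyperbolic Stoker conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the general form of Gromov's flat corner domination conjecture without the spin assumption, in every dimension $n\ge3$. The dominating manifold is shown to be globally a convex body. Combining the three-dimensional case with a variational argument, we also prove Stoker's conjecture for compact convex polyhedra in hyperbolic $3$-space.

## 1. Introduction

This paper has two aims. The first is to remove the spin hypothesis from the flat corner domination theorem of Wang and Xie [WX] (Theorem 1.2). The second is to carry its best known consequence, Stoker's conjecture, from Euclidean space to hyperbolic $3$-space (Theorem 1.3).

We write $\mathrm{Sc}$ for scalar curvature, $H$ for the mean curvature of a face, and $\theta_{ij}$ for the interior dihedral angle between adjacent faces. Euclidean balls have $H>0$. Gromov [G] proposed the following statement.

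**Conjecture 1.1** (Flat corner domination). *Let $\bar g$ be a metric on a convex polytope $P\subset\mathbb R^n$ with $\mathrm{Sc}\ge0$, with $H\ge0$ on all faces, and with dihedral angles at most those of $P$. Then $(P,\bar g)$ is locally isometric to $P$.*

In its general form the conjecture allows curved faces, and compares the model with any manifold that maps to it with nonzero degree. Wang and Xie [WX, §2.2], building on [WXY], treat this form for spin manifolds. Our first result needs no such restriction. Here a *polytope map* is a Lipschitz map that is smooth away from the faces of codimension three and preserves the codimension of boundary strata.

**Theorem 1.2.** *Let $(M,g)\subset\mathbb R^n$, $n\ge3$, be a convex body with polyhedral boundary, whose faces may be curved. Let $(N,\bar g)$ be a compact connected oriented $n$-manifold with polyhedral boundary, and let $f\colon N\to M$ be a polytope map of nonzero degree. Suppose that*

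1. *$\mathrm{Sc}(\bar g)\ge0$;*
2. *$H_{\bar g}\ge\|df|_{T\bar F}\|\cdot(H_g\circ f)$ on each face $\bar F$ of $N$;*
3. *$\theta_{ij}(\bar g)\le\theta_{ij}(g)\circ f$ on each face of codimension two.*

*Then there is an isometry $v$ of $N$ onto a convex body in $\mathbb R^n$ such that, on every face, the outer normal of $v(N)$ at $v(x)$ is the outer normal of $M$ at $f(x)$. In particular, if $M$ is a polytope, then $N$ is a convex polytope with the same facet normals.*

Condition (2) is weaker than the assumptions of [WX] that $H_{\bar g}\ge H_g\circ f$ and that $f$ does not increase distances on the boundary. The conclusion contains the flatness and all the angle identities stated there.

Li [L] proved Conjecture 1.1 for certain cones and prisms using minimal surfaces. Brendle [Br], Brendle–Wang [BW] and, for all polytopes, Bi [Bi] gave Dirac operator proofs by smoothing the boundary. Without spin, G. Wang, J. Wang, Xie and Zhu [WWXZ] recently proved a comparison theorem for smooth boundaries and deduced rigidity for smooth strictly convex models.

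We use their comparison theorem, their first variation argument, and Bi's smoothing. The new difficulty is rigidity. Their argument first identifies the boundary with that of the model, which is impossible here because the faces of a polytope can move. We instead derive a balancing identity from a deformation of $N\times[0,1]$, and then solve a Neumann problem.

Our second result concerns hyperbolic polyhedra.

**Theorem 1.3.** *Let $P,Q\subset\mathbb H^3$ be compact convex polyhedra of the same combinatorial type, with $\theta_e(P)\le\theta_e(Q)$ for every edge $e$. Then $\operatorname{vol}P\ge\operatorname{vol}Q$, with equality only if $P$ and $Q$ are congruent. In particular, a compact convex polyhedron in $\mathbb H^3$ is determined by its combinatorial type and its dihedral angles.*

The last sentence is the hyperbolic Stoker conjecture. It was known for non-obtuse polyhedra (Andreev) and for simple polyhedra [RH]. Mazzeo and Montcouquiol [MM] proved the infinitesimal version, and Montcouquiol [M] and Weiss [We] the local version. Belletti [Be] showed that it suffices to prove that the angles determine the volume; our last step is this reduction. The spherical analogue is false [Sc]. For recent polyhedral proofs in the Euclidean case, see [Wi] and its references.

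To prove Theorem 1.3, we maximize a penalized difference of volumes over all pairs in which one polyhedron dominates the other. Flat corner domination controls the degeneration of a maximizing sequence. At a maximum the two polyhedra have proportional angles and proportional edge lengths, and a count of corners rules this out. The argument is three-dimensional, and we do not settle the conjecture in $\mathbb H^n$ for $n\ge4$.

Section 2 proves Theorem 1.2 and Section 3 proves Theorem 1.3.

## 2. Dihedral rigidity of non-spin manifolds

### 2.1. Manifolds with polyhedral boundary

A *manifold with polyhedral boundary* is a manifold locally diffeomorphic to open subsets of convex polyhedra. Its faces $F_i$ are assumed embedded, and any number of them may meet at a point. Throughout this section $(N,g)$ is such a manifold, compact, connected, oriented and of dimension $n\ge3$.

Let $\eta_i$ be the outer unit normal of $F_i$, $A$ the second fundamental form, and $K$ the union of the faces of codimension at least three. We write $\|\cdot\|_{\rm tr}$ for the sum of the singular values.

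**Definition 2.1.** A *labelling* $m$ consists of Lipschitz maps $m_i\colon F_i\to S^{n-1}$, smooth off $K$, satisfying two conditions. First,
$$\langle m_i,m_j\rangle\ge\langle\eta_i,\eta_j\rangle\quad\text{on each codimension two face }F_i\cap F_j.\tag{2.1}$$
Second, there is a continuous $c\colon\partial N\to S^{n-1}$ with $\langle c,m_i\rangle>0$ on every $F_i$. Any two such maps are homotopic, and we set $\deg m=\deg c$.

For a labelling define the quadratic form
$$\mathcal F(u)=\int_N\Big(\tfrac{4(n-1)}{n-2}|\nabla u|^2+\mathrm{Sc}\,u^2\Big)+2\int_{\partial N}\big(H-\|dm\|_{\rm tr}\big)u^2 .$$

**Theorem 2.2** ([WWXZ, Theorem 2.1 and Lemma 2.2]). *If $\partial N$ is smooth and $m\colon\partial N\to S^{n-1}$ is a smooth map of nonzero degree, then $\mathcal F$ is not positive definite.*

We extend this to polyhedral boundaries. The next lemma is the construction of [Bi], adapted to variable labels.

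**Lemma 2.3.** *Let $m$ be a labelling. For each $\varepsilon>0$ there are a smooth domain $N_\varepsilon\subset N$ with boundary $\Sigma=\Sigma'\sqcup\Sigma''$, a smooth map $\nu\colon\Sigma\to S^{n-1}$ of degree $\deg m$, and a function $w\ge0$ on $\Sigma$, with the following properties.*

- *(a) The $N_\varepsilon$ are uniformly Lipschitz domains that exhaust the interior of $N$. The set $\Sigma'$ lies in the faces of $N$, and the area of $\partial N\setminus\Sigma'$ tends to $0$.*
- *(b) On $\Sigma'$ we have $|\nu-m|\le w$ and $|d\nu-S\,dm|\le w$, where $\|S\|\le1$.*
- *(c) On $\Sigma''$ we have $w\ge1$, $|A-A^+|\le w$ and $|d\nu-UA^+|\le w$, where $A^+\ge0$ and $\|U\|\le1$.*
- *(d) $\int_\Sigma wu^2\le\varepsilon\|u\|_{H^1(N_\varepsilon)}^2$ for all $u$.*

*Proof.* Take $c$ smooth and defined near $\partial N$. By a partition of unity, choose defining functions $u_i\le0$ for the faces and a vector field $Z_0$ with $Z_0u_i>0$ on $F_i$. Let $\gamma(p,q,\cdot)$ be the shortest geodesic from $p$ to $q$ in $S^{n-1}$, parametrized by $[0,1]$.

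Let $r$ be a regularized distance to $K$. Choose a cutoff $\tau$ with $\tau=0$ for $r\le\delta^2$, $\tau=1$ for $r\ge\delta$, and $|d\tau|\le C/(r|\log\delta|)$. Put $m_i'=\gamma(c,m_i,\tau)$.

Contraction of a hemisphere towards its center is $1$-Lipschitz. Hence the smooth labels $m_i'$ satisfy (2.1), and they satisfy (b) with $w=C\,\mathbf 1_{\{r<\delta\}}/(r|\log\delta|)$. The divergence theorem for $u^2Z_0/r$ and Hardy's inequality in codimension three give
$$\int_{\partial N}u^2/r\le C\|u\|^2_{H^1}.$$
So this $w$ satisfies (d) for small $\delta$. Fix such a $\delta$, and extend each $m_i'$ smoothly off $F_i$ so that it equals $c$ near $K$.

Let $\Phi$ be smooth and convex, zero exactly on $(-\infty,-1]$, with $\Phi(0)=1$. For large $\lambda$ put $N_\varepsilon=\{\sum_i\Phi(\lambda u_i)\le1\}$. The field $Z_0$ is uniformly transverse to $\Sigma$, which gives (a) and uniform extension and trace constants.

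Let $\Sigma'$ be the interior of the set where only one summand is nonzero, and put $\nu=m_i'$ there. The remainder $\Sigma''$ has area $O(1/\lambda)$. On it $A=A^++O(1)$, where
$$A^+=\frac{\lambda\sum_i\Phi''(\lambda u_i)\,du_i\otimes du_i}{|\sum_i\Phi'(\lambda u_i)\,du_i|}\Big|_{T\Sigma}\ge0 .$$
Near $K$ put $\nu=c$ and $U=0$.

Elsewhere on $\Sigma''$ only two indices $i,j$ occur. The normal of $\Sigma$ lies on the arc from $\nabla u_i/|\nabla u_i|$ to $\nabla u_j/|\nabla u_j|$. Let $\alpha$ be the length of this arc, $\beta\in[0,\alpha]$ the position of the normal on it, and $e$ the unit tangent to the arc there. Then $A^+=\kappa\,e\otimes e$ with $0\le\kappa\le C\lambda$, and differentiating the normal gives $d\beta=\kappa e+O(1)$. Put $\nu=\gamma(m_i',m_j',\beta/\alpha)$. By (2.1), $d(m_i',m_j')\le\alpha+C/\lambda$, so $d\nu=UA^++O(1)$ with $\|U\|\le1$.

Thus (c) holds with $w$ equal to a constant independent of $\lambda$. The Sobolev trace inequality gives (d) on $\Sigma''$ for large $\lambda$. Finally $\langle\nu,c\rangle>0$, so $\deg\nu=\deg m$. ∎

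**Proposition 2.4.** *If $m$ is a labelling of nonzero degree, then $\mathcal F(u)\le0$ for some nonzero $u\in H^1(N)$.*

*Proof.* Theorem 2.2 gives functions $u_\varepsilon$ of $H^1$-norm one on which the form of $(N_\varepsilon,\nu)$ is nonpositive. The potential $H-\|d\nu\|_{\rm tr}$ is at least $H-\|dm\|_{\rm tr}-Cw$ on $\Sigma'$, and at least $-Cw$ on $\Sigma''$.

Extend $u_\varepsilon$ to $N$ with bounded norm, and let $u$ be a weak limit. By (d) and compactness of the trace, $\mathcal F(u)\le0$. If $u=0$, the lower order terms would force $\|u_\varepsilon\|_{H^1(N_\varepsilon)}\to0$, a contradiction. ∎

### 2.2. Gromov's flat corner domination conjecture

The following statement refers to no model at all.

**Theorem 2.5.** *Let $m$ be a labelling of nonzero degree. Suppose that $\mathrm{Sc}\ge0$, and that $H\ge\|dm_i\|_{\rm tr}$ on each face. Then there is an isometry $v$ of $N$ onto a convex body in $\mathbb R^n$ with $dv(\eta_i)=m_i$ on each face.*

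*Proof.* **Step 1: first variations.** Proposition 2.4 gives $\mathrm{Sc}=0$ and $H=\|dm\|_{\rm tr}$. Consider a deformation $(g_s,m_s)$, $s\ge0$, of the metric and the labelling such that
$$\mathrm{Sc}(g_s)\ge s\sigma-Cs^2,\qquad H(g_s)-\|dm_s\|_{{\rm tr},g_s}\ge s\tau-Cs^2,$$
where $\sigma$ and $\tau$ are bounded. Then
$$\int_N\sigma+2\int_{\partial N}\tau\le0.\tag{2.2}$$
Otherwise, splitting $u$ into its mean and the remainder and using Poincaré's inequality, we would find that the form is positive definite for small $s>0$.

Take $g_s=g+sh$, with $h$ vanishing near the faces of codimension two, and keep $m$ fixed. The standard variation formula is
$$\int_N\dot{\mathrm{Sc}}+2\int_{\partial N}\dot H=-\int_N\langle\mathrm{Ric},h\rangle-\int_{\partial N}\langle A,h\rangle .$$
Let $D=(dm^*dm)^{1/2}$, viewed as a bilinear form. Cauchy–Schwarz gives
$$\|dm\|_{{\rm tr},g_s}\le\tfrac12(\operatorname{tr}_gD+\operatorname{tr}_{g_s}D)=\|dm\|_{\rm tr}-\tfrac s2\langle D,h\rangle+O(s^2).$$
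Applying (2.2) to $\pm h$ yields
$$\mathrm{Ric}=0,\qquad A=D\ge0.\tag{2.3}$$

**Step 2: the balancing identity $\int_{\partial N}m=0$.** Fix $a\in\mathbb R^n$ and a smooth vector field $Z$ with $\langle Z,\eta_i\rangle>\langle a,m_i\rangle$ on every $F_i$. On $N\times[0,1]$, with second coordinate $y$, consider
$$g_s=g+(dy+syZ^\flat)^2 .$$
Label the sides by $(m_i,0)$, the bottom by $(0,-1)$, and the top by the unit vector in the direction $(-sa,1)$.

The projection to $N$ is a Riemannian submersion. So the angles between the sides and the norms $\|dm_i\|_{\rm tr}$ are unchanged, and the bottom stays orthogonal to the sides. The normals of the top and of the $i$-th side have inner product $-s\langle Z,\eta_i\rangle+O(s^2)$. Their labels have inner product $-s\langle a,m_i\rangle+O(s^2)$. Hence for small $s>0$ we have a labelling, and its degree is $\pm\deg m$.

The volume form does not depend on $s$. Computing divergences of unit normals gives $\dot H=-\langle Z,\eta_i\rangle$ on the sides, $\dot H=-\operatorname{div}Z$ on the top, and $\dot H=0$ on the bottom. Also $\dot{\mathrm{Sc}}=2\operatorname{div}Z$. So (2.2), applied to the product, says that $\int_{\partial N}\langle Z,\eta\rangle\ge0$.

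We may take $Z$ to be a fixed large multiple of $Z_0$ in an arbitrarily thin neighborhood of the codimension two faces, and close to $\langle a,m_i\rangle\eta_i$ on the rest of the boundary. Therefore $\int_{\partial N}\langle a,m\rangle\ge0$ for every $a$, which proves the identity.

**Step 3: flatness.** On the domain $N_\varepsilon$ of Lemma 2.3, solve
$$\Delta v_\varepsilon=b_\varepsilon,\qquad\partial_\eta v_\varepsilon=\nu,$$
where $v_\varepsilon\colon N_\varepsilon\to\mathbb R^n$ has mean zero and $b_\varepsilon=\int_\Sigma\nu/\operatorname{vol}N_\varepsilon$. By Step 2, $b_\varepsilon\to0$. The energy estimate bounds $v_\varepsilon$ in $H^1$.

By (2.3) and polar decomposition, the estimates on $A$ and $d\nu$ in (c) also hold on $\Sigma'$, with $A^+=A$. Write $V=dv_\varepsilon|_{T\Sigma}$. Reilly's formula gives
$$\int_{N_\varepsilon}\big(|b_\varepsilon|^2-|\nabla^2v_\varepsilon|^2\big)=\int_\Sigma\big(H-2\langle d\nu,V\rangle+\langle VA,V\rangle\big).$$
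The integrand on the right is at least
$$|(V-U)(A^+)^{1/2}|^2-Cw(1+|V|^2).$$
Applying (d) to $1$ and to $|\nabla v_\varepsilon|$, we obtain $\int|\nabla^2v_\varepsilon|^2\to0$. A subsequence converges to a map $v\colon N\to\mathbb R^n$ with $\nabla^2v=0$. The weak form of the boundary condition passes to the limit, so $dv(\eta_i)=m_i$.

If $dv$ were singular, all labels would lie in one hyperplane. Then $c$ would omit its normal and would have degree zero. Hence $dv$ is a parallel isomorphism, and $N$ is flat.

The corners are convex, so a boundary point nearest to an interior point lies in the interior of a face. Since $A\ge0$, the distance to $\partial N$ is concave along geodesics. It follows that any two interior points are joined by a geodesic in the interior. Thus $v$ is injective with convex image.

**Step 4: $v$ is an isometry.** Regard $N$ as a convex body in $\mathbb R^n$. Then $dv=L$ is a constant matrix and $m=L\eta$. Put $B=L^*L-I$.

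On the faces we have $\langle B\eta,\eta\rangle=0$, and differentiating gives $AB\eta=0$. Since $dm=LA$, (2.3) gives $ABA=0$. So $B\eta$ is tangent to each face, with divergence $\operatorname{tr}(BA)=0$.

Its flux density from $F_i$ across $F_i\cap F_j$ is $\langle B\eta_i,\eta_j\rangle/\sin\theta_{ij}$, which is nonnegative by (2.1). By the divergence theorem it vanishes. The tangent field $\langle x,B\eta\rangle B\eta$ therefore has zero flux, and its divergence is $|B\eta|^2$. Hence $B\eta=0$ on all faces. The normals span $\mathbb R^n$, so $B=0$. ∎

*Proof of Theorem 1.2.* Label each face of $N$ by the outer normal of $M$ at $f(x)$. Condition (3) is (2.1). For $o$ in the interior of $M$, the map $c=(f-o)/|f-o|$ shows that the degree of this labelling is $\deg f$. Since $M$ is convex,
$$\|dm\|_{\rm tr}\le\|df|_{T\bar F}\|\,(H_g\circ f)\le H_{\bar g}.$$
Now apply Theorem 2.5. ∎

## 3. Rigidity of hyperbolic polyhedra

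### 3.1. Dual metrics

Polyhedra are now convex, three-dimensional and, unless stated otherwise, compact. An edge $e$ has length $\ell_e$ and exterior angle $\alpha_e=\pi-\theta_e$.

In the hyperboloid model write $Q=\{y:\langle y,m_i\rangle\le0\}$. The outer unit normals of its supporting planes form the *dual surface* $Q^*$ in de Sitter space. This surface has:

- a convex spherical cell $\Pi_v$ of perimeter less than $2\pi$ for each vertex $v$;
- an edge of length $\alpha_e$ for each edge $e$;
- a cone point $m_i$ of angle $2\pi+\operatorname{area}F_i$ for each face $F_i$.

The angle of $\Pi_v$ at $m_i$ is $\pi$ minus the angle of $F_i$ at $v$. We use three known results.

- **(RH)** [RH] The surfaces $Q^*$ are exactly the spherical cone metrics on $S^2$ whose cone angles exceed $2\pi$ and whose closed geodesics are longer than $2\pi$. For a fixed number of labelled faces, $Q\mapsto Q^*$ is a homeomorphism from congruence classes onto an open set of cone metrics. In particular $Q^*$ is CAT(1) and has area greater than $4\pi$.
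- **(M)** [M, Theorem 2] The $\alpha_e$ are local coordinates on the space of polyhedra of a given combinatorial type, modulo isometry.
- **(S)** Schläfli's formula $d\operatorname{vol}=\frac12\sum_e\ell_e\,d\alpha_e$ holds for any first order motion of the face planes.

For CAT(1) geometry, including Reshetnyak's majorization theorem, see [AKP].

A family of cone metrics is *smooth* if it is given by smoothly varying edge lengths on a fixed geodesic triangulation. Any other geodesic triangulation whose vertices include the points that are singular in the family can be carried along, with smoothly varying lengths.

**Lemma 3.1.** *Let $Q_s^*$ be a smooth family with a fixed set of cone points. Then $\frac d{ds}\operatorname{vol}Q_s=\frac12\sum_e\ell_e\dot\alpha_e$, where $\dot\alpha_e$ is the derivative of the distance between the two ends of the dual edge.*

*Proof.* Triangulate the cells of $Q^*$ by diagonals. We claim that the numbers $\langle m_i,m_j\rangle$ on the resulting $3k-6$ edges are local coordinates for polyhedra with $k$ faces.

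Put the origin inside $Q$ and write $m_i=(m_i^0,\vec m_i)$. A first order motion fixing these numbers gives an infinitesimal flex $\dot{\vec m}_i/m_i^0$ of the Euclidean convex polyhedron with vertices $\vec m_i/m_i^0$ and triangulated faces. Such flexes are trivial by the theorem of Dehn and Alexandrov [A, Ch. 10]. This proves the claim.

If the $m_i$ move by $O(\epsilon)$, each cell is replaced by a graph of slope $O(\epsilon)$ over its plane. So along our edges the intrinsic distance is $\arccos\langle m_i,m_j\rangle+O(\epsilon^2)$. By (RH), $Q_s$ is continuous in $s$. It is therefore differentiable, and (S) applies. ∎

**Lemma 3.2.** *Let $x\in Q^*$ be a nonsingular point. There is a smooth family $Q_s^*$, $s\ge0$, with $Q_0=Q$, in which $x$ is the only new cone point and its cone angle has positive derivative. The volume and the lengths of the edges of $Q^*$ have derivative zero at $s=0$.*

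*Proof.* Suppose $x$ is interior to $\Pi_v$. Cut $Q$ by the plane with normal $\sqrt{1+s}\,x-\sqrt s\,v$. If instead $x$ is interior to a dual edge, use the normal $\sqrt{1+s^2}\,x-sy$, where $y$ is the midpoint of the corresponding edge of $Q$.

In both cases the cells containing $x$ are replaced by the triangles that join $x$ to their other sides. The new edge lengths are smooth in $s$, and the new face has area comparable to $s$. The volume removed is $O(s^{3/2})$ in the first case and $O(s^2)$ in the second. In the second case the two halves of the dual edge change in length by $O(s^2)$. ∎

The next lemma will give the final contradiction.

**Lemma 3.3.** *There are no polyhedra $P,Q$ of the same type with $\alpha_e(Q)=t\alpha_e(P)$ and $\ell_e(Q)=\ell_e(P)/t$ for all $e$, where $0<t<1$.*

*Proof.* Let $C$ and $C'$ be convex polygons with the same side lengths, in model planes of curvatures $\kappa>\kappa'$. We claim that at least two angles of $C'$ are strictly smaller than the corresponding angles of $C$.

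Suppose not. By Reshetnyak's theorem, $C'$ is majorized by a convex polygon $C''$ of curvature $\kappa$ with the same sides. The angles and diagonals of $C''$ are at least those of $C'$. So all angles of $C''$ but one are at least those of $C$, and Cauchy's lemma gives $C''\cong C$. Hence $C'$ and $C''$ have the same angle at some vertex. The neighbors of this vertex are then strictly farther apart in $C'$ than in $C''$, a contradiction.

Rescale a face of $Q$ by $t$. The claim shows that it has at least two corners where the face angle of $Q$ is smaller than that of $P$.

Rescale a cell of $Q^*$ by $1/t$. The claim shows that each vertex has at least two corners where the face angle of $Q$ is larger than that of $P$.

With $V,E,F$ the numbers of vertices, edges and faces, there are $2E$ corners in all. Thus $2E\ge2F+2V=2E+4$, which is absurd. ∎

### 3.2. Dominations

A loop $\gamma$ of length $L<2\pi$ in $Q^*$ lies in a ball of radius $L/4$. Balls of radius less than $\pi/2$ are convex. So filling $\gamma$ inside any such ball gives the same $2$-chain $[\gamma]$, which we regard as an integer-valued function.

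Reshetnyak's theorem gives $\int|[\gamma]|<2\pi$. If three paths with common ends have pairwise length sums less than $2\pi$, then
$$[\gamma_1\gamma_2^{-1}]+[\gamma_2\gamma_3^{-1}]=[\gamma_1\gamma_3^{-1}].\tag{3.1}$$
Indeed, the two shorter paths can be deformed to the geodesic without increasing their lengths. The difference of the two sides is a constant integer during this deformation, and it is zero at the end.

Let $P$ have finite volume, with ideal vertices allowed. Let $\Gamma\subset S^2$ be its dual graph, with cells $\Pi_v$. The sum of the $\alpha_e$ around each cell is at most $2\pi$.

**Definition 3.4.** For $t<1$, a *$t$-domination* of $Q$ by $P$ is a map $\varphi\colon\Gamma\to Q^*$ such that:

- (D1) each $\varphi(e)$ has length at most $t\alpha_e(P)$;
- (D2) $\varphi$ is a uniform limit on $\Gamma$ of orientation preserving homeomorphisms $S^2\to Q^*$;
- (D3) the constant $\deg\varphi:=\sum_v[\varphi(\partial\Pi_v)]$ equals $1$.

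We write $X(\varphi)$ for the set of cone points of $Q^*$ together with the images of the vertices of $\Gamma$.

Let $D$ be a disc made of cells. Its images under the homeomorphisms in (D2) converge, off $\varphi(\Gamma)$, to a region $R(D)$. If $\varphi(\partial D)$ is shorter than $2\pi$, then $\mathbf 1_{R(D)}-[\varphi(\partial D)]$ is a constant. Evaluating outside a ball containing the loop shows that this constant is $0$ or $1$. Consequently
$$[\varphi(\partial D)]=\mathbf 1_{R(D)}\quad\text{unless}\quad\operatorname{area}R(D)>\operatorname{area}Q^*-2\pi>\tfrac12\operatorname{area}Q^*.\tag{3.2}$$
Summing over cells, we see that (D3) holds exactly when each $R(\Pi_v)$ lies in a ball of radius $t\pi/2$. This condition is stable under small perturbations and under limits.

We may always take $\varphi$ to be *taut*. This means that its image is an embedded graph with geodesic edges and vertices in $X(\varphi)$, and that edges of $\Gamma$ go to edge paths. To arrange it, minimize total length without moving vertices or lengthening any edge. In a small convex disc missing $X(\varphi)$, replacing all arcs by chords preserves (D2) and (D3). So a minimizer is geodesic away from $X(\varphi)$, and (D2) excludes transverse crossings.

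**Lemma 3.5.** *For each $t_0<1$ there is $s_0>0$ with the following property. Let $\varphi$ be a taut $t$-domination of $Q$, with $t\le t_0$, such that every point of $X(\varphi)$ is a cone point. Then there is a continuous family $Q_s$, $0\le s\le s_0$, with $Q_0=Q$, admitting $te^s$-dominations with the same set $X$, and*
$$\tfrac d{ds}\operatorname{vol}Q_s\ge\pi\operatorname{diam}Q_s .$$

*Proof.* Each complementary region of $\varphi(\Gamma)$ lies in a convex ball of radius $t_0\pi/2$. By adding diagonals, as for plane polygons, we extend $\varphi(\Gamma)$ to a geodesic triangulation with vertex set $X$. Every triangle lies in such a ball, so its perimeter is at most $2\pi\sin(t_0\pi/2)$.

Choose $s_0$ with $t_0e^{s_0}<1$ and $e^{s_0}\sin(t_0\pi/2)<1$. Let $g_s$ be the metric obtained by multiplying all edge lengths by $e^s$. By triangle comparison, the angles increase with $s$. Moreover, for $s'<s$, a broken geodesic in $g_s$ can be transported to $g_{s'}$, keeping its relative positions on the edges, with its length multiplied by at most $e^{s'-s}$.

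Suppose the condition in (RH) first fails at $s_1\le s_0$. Then $g_{s_1}$ is CAT(1), being a limit of such metrics, and it has a simple closed geodesic of length $2\pi$. For $s<s_1$ the transported loop is shorter than $2\pi$, so it bounds a disc of area less than $2\pi$. Hence one side of the geodesic has area at most $2\pi$.

By Gauss–Bonnet, that side is a hemisphere with no interior cone point. No edge of the triangulation can enter it, because edges are shorter than $\pi$ and end at cone points. This is impossible. So $g_s=Q_s^*$ for all $s\le s_0$.

The transport estimate gives $\dot\alpha_e\ge\alpha_e$. By Lemma 3.1, the derivative of the volume is at least $\frac12\sum\ell_e\alpha_e$. Santaló's formula [Sa] says that the suitably normalized measure of the planes meeting a polyhedron is $\frac12\sum\ell_e\alpha_e-\operatorname{vol}$. For a segment of length $d$ this measure is $\pi d$. The inequality follows by monotonicity. ∎

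The next lemma is where flat corner domination is used.

**Lemma 3.6.** *Let $P_j$ be polyhedra with the same dual graph $\Gamma$, and suppose $\alpha_e(P_j)\to\alpha_e^\infty$. Let $\varphi\colon\Gamma\to Q^*$ satisfy (D2), (D3), and (D1) for the numbers $\alpha_e^\infty$ and some $t<1$. After applying isometries, a subsequence converges to a three-dimensional polyhedron $P$ of finite volume. It admits a $t$-domination $\varphi'$ of $Q$ with $X(\varphi')\subset X(\varphi)$.*

*Proof.* **Step 1: the limit.** Give each vertex $v$ the weight $\operatorname{area}R(\Pi_v)$. Place the origin at a point of $P_j$ that minimizes the weighted sum of distances to the vertices. In the Klein model, pass to a subsequence along which the vertices converge to a finite set $Z$ in the closed ball. Let $P$ be its convex hull. The vertices tending to any one ideal point carry at most half of the weight; otherwise moving the origin towards that point would reduce the sum.

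If $\dim P=2$, regard $P$ as a doubly covered polygon with exterior angles $\pi$. Convergence of convex plane sections gives the following description.

- Edges of $P_j$ passing over the interior of a two-dimensional face of $P$ have $\alpha_e^\infty=0$. So $\varphi$ is constant on them, and we may ignore points of $Z$ interior to such faces.
- Let $y\notin Z$ lie on an edge $e'$ of $P$. The edges of $P_j$ passing near $y$ form a path in $\Gamma$ of $\alpha^\infty$-length $\alpha_{e'}(P)$.
- If $P$ is a segment, these edges instead form a loop of $\alpha^\infty$-length $2\pi$.

Cut off each remaining $z\in Z$ by a small sphere, or by a plane if $z$ is ideal. For large $j$ the section of $P_j$ is a disc, with two exceptions: it is empty if $P$ is a point, and it is two discs if $z$ is interior to a segment $P$. The edges meeting the boundary of such a disc form a loop $c$ in $\Gamma$, of $\alpha^\infty$-length at most $2\pi$.

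**Step 2: no degree is lost at $z$.** We claim that
$$\sum_{v\to z}[\varphi(\partial\Pi_v)]=\sum_c[\varphi(c)].\tag{3.3}$$
For ideal $z$ this follows from (3.2) and the bound on the weights.

For finite $z$, use the Klein model centered at $z$. Let $N$ be the intersection of $P_j$ with the small ball, carrying the Euclidean metric. Its faces are flat or spherical, so $H\ge0$. As $j\to\infty$, its exterior angles tend to $\alpha_e^\infty$ along edges of $P_j$, and to $\pi/2$ along the sphere.

Send each spherical face to the center of a ball of radius $t\pi/2$ containing the corresponding loop $\varphi(c)$. Join this center to the vertices of the loop by geodesics. This extends $\varphi$ to the dual graph of $N$. The degree $d$ of the extension is the difference of the two sides of (3.3).

There is a $1$-Lipschitz map $\rho\colon Q^*\to S^2$ of degree one. Take polar coordinates about a nonsingular point, and send all points at distance at least $\pi$ to the opposite pole. The Lipschitz bound is CAT(1) comparison.

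Label each face of $N$ by the $\rho$-image of its point in $Q^*$. Since $t<1$, the inequality (2.1) holds strictly for large $j$. To construct the map required in Definition 2.1, assign:

- to each face, its label;
- to each edge, the $\rho$-image of the midpoint of its path;
- to each vertex, the $\rho$-image of the center of the ball in which its cell is filled.

Interpolate linearly on the barycentric subdivision and normalize. On each dual cell, this map and the $\rho$-image of the filling lie in a common open hemisphere. So the labelling has degree $d$. If $d\ne0$, Theorem 2.5 would force equality in (2.1). Hence $d=0$, which proves (3.3).

**Step 3: the limiting domination.** If $\dim P\le1$, summing (3.3) over $z$ gives $\deg\varphi=0$, because the loops cancel in pairs. So $\dim P\ge2$.

Draw the dual graph of $P$ on $\partial P_j$, avoiding vertices and crossing each edge of $P$ once, at a point outside $Z$. Recording the faces of $P_j$ that are visited pushes this embedded graph into $\Gamma$. Composing with $\varphi$ gives a map $\varphi'$ that satisfies (D1) and (D2).

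Sliding a crossing past a point $z\in Z$ replaces one path by another with the same length bound. Their difference is the loop $\varphi(c)$ at $z$. By (3.1), the filling of each cell of $\varphi'$ is therefore the sum of the right sides of (3.3) over the points $z$ in that cell. Hence $\deg\varphi'=\deg\varphi=1$.

If $\dim P=2$, all edges of $\varphi'$ are paths shorter than $\pi$ between the same two points. Comparing each with the geodesic by (3.1) gives $\deg\varphi'=0$. Thus $\dim P=3$. ∎

### 3.3. Stoker's conjecture

**Proposition 3.7.** *If $P_0,Q_0$ have the same type and $\alpha_e(Q_0)\le\alpha_e(P_0)$ for all $e$, then $\operatorname{vol}Q_0\le\operatorname{vol}P_0$.*

*Proof.* Suppose not. By (M) we may perturb $Q_0$ so that all the angle inequalities are strict. After a reflection if necessary, the combinatorial equivalence is then a $t$-domination for some $t<1$.

Let $k$ be the number of faces. Consider all quadruples $(P,Q,\varphi,t)$ in which $P$ is compact with at most $k$ faces, $\varphi$ is a $t$-domination of $Q$ by $P$, and $|X(\varphi)|\le k+1$. Put
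$$J=\operatorname{vol}Q-\operatorname{vol}P-\frac{\epsilon}{1-t}.$$
For small $\epsilon>0$, the supremum $J_*$ is positive. Since $Q$ has at most $k+1$ faces, its volume is bounded. So $J_*$ is finite, and $t\le t_0<1$ whenever $J>0$.

**Step 1: the supremum is attained.** Take a maximizing sequence. By tightening and Lemma 3.2, we may assume that Lemma 3.5 applies to each term. Along the resulting family,
$$\dot J\ge\pi\operatorname{diam}Q_s-C.$$
Choose $R$ with $(\pi R-C)s_0>J_*$. The diameter must then be at most $R$ at some time, and $J$ does not decrease before the first such time. So we may assume $\operatorname{diam}Q_j\le R$.

The volumes of the $Q_j$ are bounded below. Passing to a subsequence, $Q_j$ converges to a polyhedron $Q$, the type of $P_j$ is constant, and $t_j$, $\alpha_e(P_j)$ and $\varphi_j$ converge.

A shortest path of length less than $\pi$ in $Q_j^*$ meets each cell in at most one segment, so it has boundedly many pieces. Thus distances less than $\pi$, and hence lengths, can only decrease in the limit. Conditions (D2) and (D3) and the bound on $|X|$ also pass to the limit.

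Lemma 3.6 now gives a finite volume polyhedron $P$ that $t$-dominates $Q$. By Fatou's lemma this pair has $J\ge J_*$.

Suppose $P$ has an ideal vertex. Dilate $P$ by a factor $\tau<1$ about an interior point, in the Klein model. The angles change by $O(1-\tau)$, so the compact polyhedron $\tau P$ admits a $(t+O(1-\tau))$-domination of $Q$. On the other hand,
$$\frac d{d\tau}\operatorname{vol}(\tau P)=\tau^2\int_{\partial P}\frac{\langle x,\eta\rangle}{(1-\tau^2|x|^2)^2}\longrightarrow\infty\qquad(\tau\to1),$$
because the limiting integral diverges at the ideal vertex. Hence $J>J_*$ for $\tau$ near $1$, a contradiction. So $P$ is compact and we have a maximizer. Take $\varphi$ taut.

By (M) and (S), every $\varphi(e)$ has length exactly $t\alpha_e(P)$; otherwise we could decrease $\alpha_e(P)$ and with it $\operatorname{vol}P$. For the same reason, no admissible change of $\varphi$ can shorten one edge without lengthening another.

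More generally, let $(Q_s,\varphi_s)$, $s\ge0$, be a variation preserving (D2), (D3) and $|X|\le k+1$, with edge lengths $L_e(s)$. By (M), we can let $P$ follow it with angles $L_e(s)/t$. Maximality gives
$$\frac d{ds}\Big|_{0}\operatorname{vol}Q_s\le\frac12\sum_e\frac{\ell_e(P)}t\,\dot L_e .\tag{3.4}$$

**Step 2: $\varphi$ covers exactly the edges of $Q^*$.** Choose a geodesic triangulation of $Q^*$ containing both $\varphi(\Gamma)$ and the edges of $Q^*$. We take its vertices to be the points of $X=X(\varphi)$ and the transverse crossings of these two graphs.

For an edge $\sigma$ of the triangulation, let $x_\sigma$ be its length, and define two weights:

- $a_\sigma$ is the sum of $\ell_e(P)/t$ over all passages of edges $e$ of $\Gamma$ along $\sigma$;
- $b_\sigma=\ell_{e'}(Q)$ if $\sigma$ lies in an edge $e'$ of $Q^*$, and $b_\sigma=0$ otherwise.

We show that $a=b$.

Let $\kappa_y$ be the total angle at a vertex $y$. Given numbers $\psi_y$, let $\psi$ be the interpolating function that is, on each triangle, the restriction of a linear function on $\mathbb R^3$. Its *crease* along $\sigma$ is the sum of its two inward normal derivatives, which is constant along $\sigma$. Differentiating the spherical law of cosines gives
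$$\operatorname{crease}_\sigma(\psi)=\sum_y\psi_y\,\frac{\partial\kappa_y}{\partial x_\sigma}.\tag{3.5}$$
A function with no creases that vanishes at the cone points is zero on every cell of $Q^*$. So the differentials $d\kappa_y$ at the nonsingular vertices are independent.

Every $\dot x$ annihilated by these differentials is thus tangent to a smooth family with the same cone points. By (RH), Lemma 3.1 and (3.4), applied in both directions, $(a-b)\cdot\dot x=0$. Hence $a-b$ is the crease of a function $\psi$ that vanishes at all cone points.

For a nonsingular $y\in X$, the variation of Lemma 3.2 does not enlarge $X$. It has $b\cdot\dot x=0$, and (3.4) gives $a\cdot\dot x\ge0$. By (3.5), $\psi_y\ge0$.

Inside a cell of $Q^*$ all creases are nonnegative, so the homogeneous extension of $\psi$ is convex there. It vanishes at the vertices of the cell, so $\psi\le0$. Therefore $\psi=0$ on $X$.

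Consider a segment of $\varphi(\Gamma)$ between consecutive points of $X$. Its length is less than $\pi$. Along it $\psi''+\psi$ is a sum of strictly negative point masses, one at each transverse crossing with an edge of $Q^*$. If there were a crossing, $\psi$ would be positive inside the segment, which is impossible. So all vertices lie in $X$. Thus $\psi=0$ and $a=b$.

**Step 3: each cone point is visited once.** Fix a cone point $m$, dual to a face $F$ of $Q$. Call the finitely many points of $\varphi^{-1}(m)$ *visits*. Call the germs of edges issuing from them *strands*.

An embedding close to $\varphi$ orders the strands cyclically. Strands along the same edge of $Q^*$ are consecutive, and different visits do not interlace. Since $a=b$, we can divide $\partial F$ into segments in this order, with one segment of length $\ell_e(P)/t$ for each strand of $e$, lying on the corresponding side of $F$.

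Because visits do not interlace, some visit has consecutive strands. It cannot be interior to an edge of $\Gamma$. Its two strands would enclose an empty angle less than $\pi$, and we could shorten that edge by cutting the corner. So every cone point is the image of a vertex, and $|X|\le k$.

Suppose $m$ has another visit. The segments of the chosen visit form a proper arc $I\subset\partial F$. Neither $I$ nor its complement lies in a single side, since otherwise we could slide the corresponding visits along that dual edge and shorten their strands. So the chord $\omega$ joining the ends of $I$ passes through the interior of $F$.

Let $\xi$ be the unit normal of $\omega$ in the plane of $F$, pointing towards $I$. Let $F'$ be the part of $F$ on that side. Define $Q_s$ by cutting $Q$ with the plane whose normal is $m_s=\cos s\,m+\sin s\,\xi$.

For a side $f$ of $F$ with outer conormal $\xi_f$, the exterior angle between the neighboring face and the new plane has derivative $\dot\alpha_f=-\langle\xi_f,\xi\rangle$. The function $u=\langle\cdot,\xi\rangle$ satisfies $\Delta u=2u$ on $F$. So the divergence theorem gives
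$$\frac d{ds}\Big|_0\operatorname{vol}Q_s=-\int_{F'}u=\frac12\Big(|\omega|+\sum_f|I\cap f|\,\dot\alpha_f\Big).\tag{3.6}$$

Move the chosen visit to $m_s$, and modify $\varphi$ as follows.

- If $f\subset I$, transfer its dual edge to the new edge ending at $m_s$, keeping the distances from the other end.
- If an end of $I$ is interior to $f$, the old dual edge survives and borders a thin triangular cell with vertex $m_s$. Redirect the last segments of the chosen strands to $m_s$ through this cell.
- All other dual edges survive with the same lengths, and we keep $\varphi$ on them.

This preserves (D2) and (D3), and $|X|\le k+1$. Each chosen strand along $f$ changes in length by $s\dot\alpha_f+O(s^2)$, and nothing else changes. The right side of (3.4) is therefore $\frac12\sum_f|I\cap f|\dot\alpha_f$. This contradicts (3.6), since $|\omega|>0$.

**Step 4: conclusion.** Each cone point now has exactly one preimage, and it is a vertex. Suppose a vertex of $\Gamma$ were mapped to the interior of an edge of $Q^*$. The preimages of the two ends of that edge would separate it from the preimages of the other cone points. This is impossible, because $\Gamma$ is $3$-connected.

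Hence each edge of $\Gamma$ runs along a single edge of $Q^*$. Since $\Gamma$ has no multiple edges, $\varphi$ is an isomorphism of graphs. So $P$ and $Q$ have the same type, and $\alpha_e(Q)=t\alpha_e(P)$. The identity $a=b$ says that $\ell_e(Q)=\ell_e(P)/t$. This contradicts Lemma 3.3. ∎

*Proof of Theorem 1.3.* The inequality is Proposition 3.7. Suppose the volumes are equal.

If $\alpha_e(Q)<\alpha_e(P)$ for some $e$, then decreasing $\alpha_e(P)$ slightly would contradict the inequality, by (M) and (S). So all the angles agree.

By (M), we may vary the angles of $P$ and $Q$ together. The inequality applies in both directions, so the volumes remain equal. Then (S) gives $\ell_e(P)=\ell_e(Q)$ for all $e$.

We finish with Stoker's argument [St]. Mark each corner with the sign of the difference of the two face angles. Corresponding faces have equal sides, and so do corresponding dual cells. By Cauchy's lemma, around each face and each vertex there are either no signs or at least four sign changes.

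Cauchy's combinatorial lemma, applied to the planar incidence graph of vertices and faces, shows that there are no signs at all. Corresponding faces are therefore congruent, and so are $P$ and $Q$. ∎
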